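\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand\KK{\mathbb K}
\newcommand\RR{\mathbb R}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\HH{\mathcal H}
\newcommand\PP{\mathcal P}
\newcommand\hfrak{\mathfrak h}
\newcommand\sig{\sigma}
\newcommand\de{\delta}
\newcommand\la{\lambda}
\newcommand\eps{\varepsilon}
\newcommand\Cbar{\overline C}
\newcommand\wh{\widehat}
\DeclareMathOperator\Cone{Cone}
\DeclareMathOperator\Int{int}
\DeclareMathOperator\hgt{ht}
\DeclareMathOperator\Fract{Fract}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Lie{Lie}

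\begin{document}

\title{Total positivity in Poisson nilpotent algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Poisson nilpotent algebra (or Poisson-CGL extension) has a totally nonnegative part, whose cells correspond to the torus-invariant Poisson prime ideals, and that this cell decomposition is regular, i.e., it is the product of a Euclidean space with the cone on a regular CW ball. Consequently, over any field of characteristic zero, every open interval in the poset of these ideals is a piecewise linear sphere.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper determines the topology of the poset of torus-invariant Poisson prime ideals in a Poisson nilpotent algebra. Goodearl and Launois \cite{GL2} showed that the Poisson prime spectra of these algebras are catenary. We show that the intervals between invariant primes are not merely graded, but are spheres. The reason is geometric: the invariant primes index the cells of a totally nonnegative space, and the cells fit together regularly.

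The model is the space of matrices, where Goodearl, Launois and Lenagan \cite{GLL} matched the invariant Poisson primes with the cells of totally nonnegative matrices. Those cells belong to the theory of total positivity of Lusztig \cite{Lus} and Rietsch \cite{Rie}. The regularity conjectures of that theory were settled by Hersh \cite{Her} for unipotent groups (a conjecture of Fomin and Shapiro \cite{FS}), by Galashin, Karp and Lam \cite{GKL} for flag varieties, and by Bao and He \cite{BH1,BH2} for Kac--Moody flag varieties and their twisted products. The recent papers of He and Xie \cite{HX1,HX2} treat twisted flag varieties and the wonderful compactification. Poisson nilpotent coordinates on homogeneous spaces were related to total positivity by Lu and Yu \cite{LY}. On the algebraic side, Nowlin \cite{Now} identified the invariant primes of certain quantum nilpotent algebras with Bruhat intervals by an iterative procedure.

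These results rely on a Lie group or a Coxeter group. A general Poisson nilpotent algebra comes with neither, and its axioms do not mention positivity. We derive the positive structure, the cell decomposition and its regularity from the axioms alone.

\subsection{Poisson nilpotent algebras}
For a Poisson algebra $A$, the notation $A[x;\sig,\de]_p$ stands for $A[x]$ with a Poisson bracket which extends that of $A$ and has $\{x,a\}=\sig(a)x+\de(a)$ for $a\in A$. Consider
\[
R=\KK[x_1]_p[x_2;\sig_2,\de_2]_p\cdots[x_N;\sig_N,\de_N]_p\,,\qquad N\ge1,
\]
and put $R_k=\KK[x_1,\dots,x_k]$ and $\sig_1=\de_1=0$.

\begin{definition}[{\cite[Definition 5.1]{GY}}]
The algebra $R$ is \emph{Poisson nilpotent} if a torus $\HH$ acts rationally on it by Poisson automorphisms and, for each $k$:
\begin{enumerate}
\item[(i)] $x_k$ is an $\HH$-eigenvector;
\item[(ii)] $\de_k$ is locally nilpotent on $R_{k-1}$;
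\item[(iii)] some $h_k\in\Lie\HH$ acts on $R_{k-1}$ as $\sig_k$ and on $x_k$ by a scalar $\la_k\neq0$.
\end{enumerate}
We write $\PP(R)$ for the set of $\HH$-stable Poisson prime ideals of $R$, ordered by inclusion, and we set $e_k=\la_k^{-1}\de_k$.
\end{definition}

Replacing $x_k$ by $cx_k$, with $c\in\KK^*$, preserves these conditions and replaces $e_k$ by $ce_k$.

\subsection{The nonnegative part}
Let $\KK=\RR$. Being locally nilpotent, $e_k$ generates a polynomial flow $\phi^k_s$ on $\RR^{k-1}$, given by $a(\phi^k_sp)=(\exp(se_k)a)(p)$. Starting from a point $Z_0=\RR^0$, define
\begin{equation}\label{Zrec}
\begin{split}
Z_k={}&\{(\phi^k_{1/\xi}\,p,\ \xi)\mid p\in Z_{k-1},\ \xi>0\}\\
&\cup\{(p,0)\mid p\in Z_{k-1}\text{ is fixed by the flow }\phi^k\}.
\end{split}
\end{equation}
We call $Z_R=Z_N\subseteq\RR^N$ the \emph{totally nonnegative part} of $R$. For $P\in\PP(R)$, let $V(P)\subseteq\RR^N$ be the zero set of $P$, and put
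\[
S_P=V(P)\setminus\bigcup_{Q\in\PP(R),\ Q\supsetneq P}V(Q),\qquad C_P=Z_R\cap S_P .
\]
For the standard bracket on matrices, \eqref{Zrec} is the restoration algorithm of \cite{GLL}, and the $C_P$ are the usual totally nonnegative cells.

A \emph{PL regular cell complex} is a compact polyhedron partitioned into the interiors of finitely many piecewise linear (PL) balls, its \emph{closed cells}, such that the boundary of each closed cell is a union of others. We write $\Cone(L)$ for the unbounded cone on $L$; the cone on the empty set is a point. Our main result is

\begin{theorem}\label{main}
Let $R$ be a Poisson nilpotent algebra over $\RR$. After changing the signs of some of the $x_k$, the following hold.

{\rm(a)} For every $P\in\PP(R)$, the set $C_P$ is semialgebraically homeomorphic to $\RR^{\dim R/P}$, its vanishing ideal is $P$, and its closure is $\Cbar_P=\bigsqcup_{Q\supseteq P}C_Q$.

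{\rm(b)} $\PP(R)$ has a largest element $M$; put $m=\dim R/M$. There are a PL regular cell complex $L$, which is a ball of dimension $N-m-1$ and has closed cells $\Lambda_P$ indexed by the $P\ne M$, and a semialgebraic homeomorphism
\[
Z_R\longrightarrow\RR^m\times\Cone(L)
\]
taking each $\Cbar_P$ onto $\RR^m\times\Cone(\Lambda_P)$. Here $\Lambda_M=\varnothing$.

{\rm(c)} There is a semialgebraic homeomorphism from $Z_R$ onto the orthant $\RR_{\ge0}^N$ which takes each $\Cbar_P$ onto a union of coordinate faces.
\end{theorem}

Working over $\RR$ loses nothing, because of the following rigidity property.

\begin{theorem}\label{rational}
Let $R$ be a Poisson nilpotent algebra over any field $\KK$ of characteristic zero. The $x_k$ can be rescaled so that all the $e_k$ have rational coefficients. The algebra $R_\QQ=\QQ[x_1,\dots,x_N]$ then has a Poisson nilpotent structure with the same weights and the same $e_k$, and extension of scalars is a poset isomorphism $\PP(R_\QQ)\to\PP(R)$.
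\end{theorem}

The original bracket need not be defined over $\QQ$. Combining the two theorems gives

\begin{corollary}\label{spheres}
Let $R$ be a Poisson nilpotent algebra over a field of characteristic zero. For any $P\subsetneq Q$ in $\PP(R)$, the order complex of the open interval $(P,Q)$ is a PL sphere of dimension $\hgt(Q/P)-2$. In particular, $\PP(R)$ is Eulerian and Cohen--Macaulay, and it is a CW poset in the sense of \cite{Bj}.
\end{corollary}

The proofs go by induction on $N$ and use the Poisson version \cite{GL1,LL} of Cauchon's deletion of derivations \cite{Cau}. The strategy of combining local product structures with an induction on links comes from \cite{FS,GKL}. Here the product structures are supplied by Hamiltonian flows, and the links are identified by means of the flows $\phi^k$. Part (c) of Theorem \ref{main} uses a version of Reading's zipping construction \cite{Rea} and was suggested by subword complexes \cite{KM}.

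\subsection{Notation and conventions}
The base field $\KK$ has characteristic zero, and tori are split. The action of $\HH$ is thus a grading by the character lattice $X(\HH)$, and $\hfrak=\Lie\HH=\Hom(X(\HH),\KK)$ acts by Poisson derivations. An \emph{invariant ideal} is a homogeneous Poisson ideal. Closures of subsets of $\RR^N$ are Euclidean closures, manifolds may have boundary, and the empty set is the sphere of dimension $-1$.

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background and preliminaries}

\subsection{Poisson polynomial algebras}
Let $\sig$ be a derivation of both the product and the bracket of a Poisson algebra $A$, and let $\de$ be a derivation of the product. By \cite[Theorem 1.1]{Oh}, the Poisson algebra $A[X;\sig,\de]_p$ exists if and only if
\begin{equation}\label{ore}
\de\{a,b\}=\{\de a,b\}+\{a,\de b\}+\sig(a)\de(b)-\de(a)\sig(b)\qquad\forall\,a,b\in A.
\end{equation}
This condition is linear in $\de$. By the Jacobi identity, it holds whenever $\de=\{d,-\}-d\sig$.

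\begin{lemma}[{\cite[Lemma 2.4]{GL2}}]\label{minimal}
In a Poisson nilpotent algebra, every prime minimal over an invariant ideal is invariant.
\end{lemma}

\begin{proposition}[{\cite[Proposition 4.1, Lemma 5.1]{GL2}}]\label{cauchon}
Let $R=A[X;\sig,\de]_p$ be the last step of a Poisson nilpotent algebra, and let $e=e_N$.

{\rm(a)} Give $Y$ the degree of $X$. There is an isomorphism of graded Poisson algebras $\theta:A[Y^{\pm1};\sig,0]_p\to R[X^{-1}]$ with $\theta(Y)=X$ and
\[
\theta(a)=\sum_{l\ge0}\frac{(-1)^l}{l!}\,e^l(a)X^{-l}\qquad\forall\,a\in A.
\]

{\rm(b)} If $P\in\PP(R)$, then $P\cap A$ is an $e$-stable member of $\PP(A)$. At most two members of $\PP(R)$ have the same contraction to $A$.
\end{proposition}

\subsection{Tame topology}\label{tame}
\emph{Definable} will mean definable in the o-minimal structure $\RR_{\mathrm{an}}$. Semialgebraic sets are definable, as are restrictions of analytic maps to compact boxes. We use four standard facts. In the first two, semialgebraic data give semialgebraic conclusions.

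\begin{enumerate}
\item[(T1)] A compact definable set has a definable triangulation compatible with any finitely many definable subsets \cite[Chapter 8]{vdD}.
\item[(T2)] (Hardt) Given a continuous definable map $f:Y\to\RR^l$ and finitely many definable subsets of $Y$, there is a finite definable partition of $\RR^l$ such that $f$ is \emph{trivial} over each piece, that is, definably isomorphic to a product projection, compatibly with the subsets \cite[Chapter 9]{vdD}.
\item[(T3)] (Shiota) If two compact polyhedra, with finite families of subpolyhedra, are definably homeomorphic, then they are PL homeomorphic \cite[Theorem 2.1]{Sh}; see also \cite{SY}.
\item[(T4)] The closure of the complement of a PL $n$-ball in a PL $n$-sphere is a PL ball. Call a PL $(n-1)$-ball in the boundary of a PL $n$-ball a \emph{face}. A PL homeomorphism between faces of two PL $n$-balls extends to the balls. Two PL $n$-balls which meet in a common face form a PL ball, whose interior is the union of their interiors and that of the face \cite[Chapter 3]{RS}.
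\end{enumerate}

Let $\rho:Y\to[0,\infty)$ be continuous, proper and definable, with $\rho^{-1}(0)=\{y\}$. By (T2), $\rho$ is trivial over $(0,\eta]$ for small $\eta$. For any $\eta$ with this property, $\{\rho\le\eta\}$ is a cone with base $\{\rho=\eta\}$. By (T1) and (T3), the PL type of the base depends only on the definable germ of $Y$ at $y$. It is the \emph{link} of $Y$ at $y$.

From now on, charts of manifolds are required to be definable. A \emph{ball} is a set definably homeomorphic to a simplex, and an \emph{open ball} is one definably homeomorphic to some $\RR^n$. A locally closed definable set is a manifold at a point exactly when the link there is a PL sphere (an interior point) or a PL ball (a boundary point). In particular, a definable triangulation of a manifold is a PL manifold.

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Regular decompositions}

This section contains the general topological results that we need: three lemmas, and a proposition which passes from local to global regularity.

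\begin{lemma}\label{cancel}
Let $Y$ be locally closed and definable. Then $Y\times\RR^k$ is a manifold at $(y,0)$ if and only if $Y$ is a manifold at $y$. In that case, $(y,0)$ is a boundary point if and only if $y$ is.
\end{lemma}

\begin{proof}
One direction is clear. For the other, triangulate $Y$ near $y$, with $y$ a vertex. The link of $Y$ at $y$ is the link of a $k$-simplex through $(y,0)$ in a triangulation of the product. In a PL manifold, links of interior simplices are PL spheres and links of boundary simplices are PL balls.
\end{proof}

\begin{lemma}\label{recognize}
A compact manifold $D$ whose interior is an open ball is a ball.
\end{lemma}

\begin{proof}
We may assume that $D$ is a PL manifold of dimension $n>0$. Let $D^+$ be obtained by attaching a compact cone on $\partial D$, with apex $v$. A collar of $\partial D$ gives a definable homeomorphism from $D^+\setminus\{v\}$ to $\Int D$, and hence to $\RR^n$. It extends to a definable homeomorphism $D^+\to S^n$ of one-point compactifications. By (T3), $D^+$ is a PL sphere. The attached cone is the star of a vertex, so it is a PL ball, and $D$ is a ball by (T4).
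\end{proof}

\begin{lemma}\label{nozeros}
Let $g$ be a nonzero real Laurent polynomial in $n$ variables, and let $W$ be its zero set in $C=\RR_{>0}^n$. If $C\setminus W$ is homeomorphic to $\RR^n$, then $W=\varnothing$.
\end{lemma}

\begin{proof}
Suppose that $W\neq\varnothing$, and let $k=\dim W<n$. We use Borel--Moore homology with coefficients in $\ZZ/2$. The Zariski closure of $W$ in $(\RR^*)^n$ has dimension $k$, and $W$ is open and closed in it. Every real algebraic set has a fundamental class \cite{BoHa}, and restricting it to $W$ shows that $H_k(W)\ne0$. Now consider the exact sequence
\[
H_{k+1}(C)\to H_{k+1}(C\setminus W)\to H_k(W)\to H_k(C)=0.
\]
The first map is an isomorphism: it matches the fundamental classes if $k+1=n$, and both groups vanish otherwise. Hence $H_k(W)=0$, a contradiction.
\end{proof}

\begin{definition}
Let $\PP$ be a finite poset and $Z\subseteq\RR^N$ a semialgebraic set. A partition of $Z$ into semialgebraic sets $C_P$, for $P\in\PP$, is a \emph{regular decomposition} if, for all $P$:
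\begin{enumerate}
\item[(R1)] $C_P$ is semialgebraically homeomorphic to a Euclidean space;
\item[(R2)] the closure $\Cbar_P$ of $C_P$ in $\RR^N$ is $\bigsqcup_{Q\ge P}C_Q$;
\item[(R3)] $\Cbar_P$ is a manifold with interior $C_P$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{global}
Let $Z=\bigsqcup C_P$ be a regular decomposition, where $\PP$ has a largest element $M$, and put $m=\dim C_M$. Let $L$ be a PL regular cell complex with closed cells $\Lambda_P$, for $P\ne M$, such that
\[
\dim\Lambda_P=\dim C_P-m-1\qquad\text{and}\qquad \Lambda_Q\subseteq\Lambda_P\iff Q\ge P.
\]
Put $\Lambda_M=\varnothing$. Then there is a semialgebraic homeomorphism $Z\to\RR^m\times\Cone(L)$ taking each $\Cbar_P$ onto $\RR^m\times\Cone(\Lambda_P)$.
\end{proposition}

\begin{proof}
Choose $r_0$ such that the norm on $Z$ is trivial over $[r_0,\infty)$, compatibly with the cells, and fix $r>r_0$. Stretching $[r_0,r)$ onto $[r_0,\infty)$ gives a semialgebraic homeomorphism $Z\cap\{|z|<r\}\to Z$ which preserves cells.

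Put $D_P=\Cbar_P\cap\{|z|\le r\}$. By triviality and Lemma \ref{cancel}, $D_P$ is a compact manifold with interior $C_P\cap\{|z|<r\}$. This interior is semialgebraically homeomorphic to $C_P$, so $D_P$ is a ball by Lemma \ref{recognize}. Triangulate $Z\cap\{|z|\le r\}$ semialgebraically so that all the $D_P$ are subpolyhedra. They are PL balls by (T3).

Write $c\Lambda$ for the compact cone on $\Lambda$, and put $D'_P=[-1,1]^m\times c\Lambda_P$. We construct compatible PL homeomorphisms $D'_P\to D_P$ by downward induction on $P$, starting with any choice for $P=M$. For $P\ne M$, the maps already constructed give a PL homeomorphism
\[
[-1,1]^m\times c(\partial\Lambda_P)=\bigcup_{Q>P}D'_Q\longrightarrow\bigcup_{Q>P}D_Q\subseteq\partial D_P .
\]
Its source is a face of $D'_P$, so its image is a face of $D_P$. By (T4), it extends to $D'_P\to D_P$.

The resulting homeomorphism takes $\bigcup_P\Int D'_P=(-1,1)^m\times(cL\setminus L)$ onto $\bigcup_P\Int D_P=Z\cap\{|z|<r\}$. The proposition follows.
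\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A construction of the invariant primes}\label{primes}

\subsection{Basic assumptions}\label{assume}
In Sections \ref{primes}--\ref{cells}, $R=A[X;\sig,\de]_p$ is Poisson nilpotent, with $A=R_{N-1}$ and $X=x_N$. We write $h,\la,e$ for $h_N,\la_N,e_N$, and $\chi$ for the degree of $X$. The derivation $e$ is homogeneous of degree $\chi$ and satisfies \eqref{ore}.

We call $J\in\PP(A)$ \emph{fixed} if $e(A)\subseteq J$, \emph{mobile} if $e(J)\subseteq J$ but $J$ is not fixed, and \emph{unstable} if $e(J)\nsubseteq J$. Put
\[
\wh J=\theta(J)R[X^{-1}]\cap R,\qquad J^\flat=\wh J\cap A,\qquad J^0=J+RX,
\]
the last only when $J$ is fixed.

\subsection{Primes and their charts}
The first two lemmas are a form of the Poisson deleting derivations algorithm; compare \cite{GL1,LL}.

\begin{lemma}\label{list}
{\rm(a)} The map $J\mapsto\wh J$ is a poset isomorphism from $\PP(A)$ onto the set of members of $\PP(R)$ which do not contain $X$. Those which contain $X$ are the $J^0$, for $J$ fixed. In particular, $\PP(R)$ is finite.

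{\rm(b)} $J^\flat$ is the largest $e$-stable ideal contained in $J$, and $J^\flat\in\PP(A)$. If $J$ is $e$-stable, then $\wh J=RJ$.

{\rm(c)} $\PP(R)$ has a largest element.
\end{lemma}

\begin{proof}
(a) On $A[Y^{\pm1};\sig,0]_p$ we have
\begin{equation}\label{euler}
h-Y^{-1}\{Y,-\}=\la\,Y\partial_Y .
\end{equation}
Hence an invariant ideal of this algebra is graded by $Y$-degree, and so it is generated by its intersection with $A$. Conversely, invariant ideals of $A$ extend to invariant ideals. The first statement now follows from Proposition \ref{cauchon}(a). The second follows from $\{X,a\}\equiv\la e(a)\pmod{RX}$.

(b) For $a\in A$ we have $\theta^{-1}(a)=\sum_l e^l(a)Y^{-l}/l!$. Thus $a\in\wh J$ if and only if $e^l(a)\in J$ for all $l\ge0$. If $J$ is $e$-stable, then $\theta$ maps $J[Y^{\pm1}]$ onto $J[X^{\pm1}]$.

(c) By induction, $\PP(A)$ has a largest element $K$. If $K$ is fixed, then $K^0$ is largest in $\PP(R)$. If not, then no prime is fixed, and $\PP(R)\cong\PP(A)$.
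\end{proof}

Define Laurent polynomial rings $T_P$ recursively by
\[
T_{J^0}=T_J\qquad\text{and}\qquad T_{\wh J}=T_J[Y^{\pm1};\sig,0]_p\,,
\]
starting from $\KK$ when there are no variables. We embed $R/\wh J$ in $T_{\wh J}$ by means of $\theta^{-1}$, and we call $T_P$ the \emph{chart} of $P$. Note that the ideals in $\PP(R)$, and their charts as graded rings, are constructed from the grading and the $e_k$ alone, by operations which commute with field extension.

\begin{lemma}\label{chart}
The chart $T_P=\KK[t_1^{\pm1},\dots,t_n^{\pm1}]$ is a localization of $R/P$. Its variables are homogeneous and satisfy $\{t_i,t_j\}\in\KK t_it_j$. Its module of derivations is generated by $\hfrak$ and the derivations $\{a,-\}$ for $a\in R$. Consequently, every nonzero invariant ideal of $R/P$ generates the unit ideal of $T_P$.
\end{lemma}

\begin{proof}
The first two statements follow by induction. Let $\mathcal D$ be the module generated by the given derivations. It contains $\{b,-\}$ for all $b\in T_P$, by the quotient rule. If $P=\wh J$, then $Y\partial_Y\in\mathcal D$ by \eqref{euler}. Modulo multiples of $Y\partial_Y$, the elements of $\hfrak$ and the $\{b,-\}$ for $b\in T_J$ agree with the corresponding derivations of $T_J$, extended so as to kill $Y$. Induction now gives the third statement, the case $P=J^0$ being immediate. For the last one, an ideal of $T_P$ which is stable under all derivations is $0$ or $T_P$.
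\end{proof}

\subsection{Partners}
For $J=0$, the element $d_J$ below also appears in the construction of Poisson prime elements in \cite{GY}.

\begin{proposition}\label{partner}
Let $J\in\PP(A)$ be mobile.

{\rm(a)} There is a nonzero $d=d_J\in T_J$, homogeneous of degree $\chi$, such that $\la e=\{d,-\}-d\sig$ on $T_J$.

{\rm(b)} There is exactly one unstable $J'\in\PP(A)$ with $(J')^\flat=J$. The ideal $\wh{J'}$ is the kernel of the map $R\to T_J$ given by $X\mapsto d$, and $\dim A/J'=\dim A/J-1$. Every unstable member of $\PP(A)$ is $J'$ for a unique mobile $J$.

{\rm(c)} The ideal $\{a\in A/J\mid ad\in A/J\}$ is nonzero and invariant. The ideal $J'+Ae(J')$ is invariant and properly contains $J'$.
\end{proposition}

\begin{proof}
(a) Write $\{t^u,t^v\}=\omega(u,v)t^{u+v}$ and $\sig(t^u)=\varsigma(u)t^u$ for $u,v\in\ZZ^n$. The derivation $\de$ extends to $T_J$, where it still satisfies \eqref{ore}. It has the form
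\[
\de(t^u)=\sum_w\nu_w(u)\,t^{u+w}
\]
for finitely many nonzero additive maps $\nu_w:\ZZ^n\to\KK$. Each $t^w$ that occurs has degree $\chi$, so $\varsigma(w)=\la$. Put $\mu_w=\omega(w,-)-\varsigma$. Then $\mu_w(w)=-\la\neq0$. Comparing coefficients of $t^{u+v+w}$ in \eqref{ore} gives
\[
\nu_w(u)\mu_w(v)=\nu_w(v)\mu_w(u).
\]
Taking $v=w$, we get $\nu_w=c_w\mu_w$ for some $c_w\in\KK^*$. The element $d=\sum c_wt^w$ has the required properties. It is nonzero because $J$ is not fixed.

(b) In $T_J[X]$, the element $X-d$ is homogeneous and $\{X-d,a\}=\sig(a)(X-d)$ for $a\in T_J$. Hence the kernel in question belongs to $\PP(R)$. It contracts to $J$, it does not contain $X$, and it differs from $RJ=\wh J$. By Lemma \ref{list}, it equals $\wh{J'}$ for some $J'\ne J$ with $(J')^\flat=J$, and such a $J'$ is unstable. Uniqueness follows from Proposition \ref{cauchon}(b). Since $R/\wh{J'}$ and $A/J$ have the same fraction field, $\dim A/J'+1=\dim A/J$. Finally, if $K$ is unstable, then $K^\flat$ is not fixed, because any prime containing a fixed prime is fixed. Thus $K^\flat$ is mobile and $K=(K^\flat)'$.

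(c) Both ideals are homogeneous, the first is nonzero, and the second properly contains $J'$. If $a,ad,b\in A/J$, then
\[
\{a,b\}d=\{ad,b\}-\sig(b)ad-a\de(b)\in A/J,
\]
so the first ideal is Poisson. For $a\in J'$ and $b\in A$, equation \eqref{ore} shows that $\{e(a),b\}\in J'+Ae(J')$, so the second is Poisson too.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rational forms}

\begin{proof}[Proof of Theorem \ref{rational}]
Choose a $\QQ$-linear map $\varphi:\KK\to\QQ$ with $\varphi(\la_k)\ne0$ for all $k$. For $a,b\in R_\QQ$, let $\{a,b\}_\varphi$ be the result of applying $\varphi$ to the coefficients of $\{a,b\}$. We show by induction on $N$ that, after rescaling, the $e_k$ are rational and $\{-,-\}_\varphi$ is Poisson nilpotent, with the same $e_k$ and with $\varphi\circ h_k$ in place of $h_k$. The statement about $\PP(R)$ then follows from the remark preceding Lemma \ref{chart}.

Assume the assertion for $A$. The members of $\PP(A)$ and their charts are then defined over $\QQ$. Let $\sig_\varphi$ be the derivation given by $\varphi\circ h$. It suffices to make $e$ rational. Indeed, applying $\varphi$ to \eqref{ore} for $e$ then gives the same identity for $\{-,-\}_\varphi$ and $\sig_\varphi$, and so the required extension exists.

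We may assume that $e\ne0$, so that the zero ideal is mobile. Let $d=d_0=\sum c_wt^w$, and keep the notation of the proof of Proposition \ref{partner}.

\smallskip
\emph{Step 1. We show that}
\begin{equation}\label{phiinner}
\varphi(\la)\,e=\{d,-\}_\varphi-d\sig_\varphi ,
\end{equation}
where the bracket and $\sig_\varphi$ are extended $\KK$-linearly. The argument is the usual one for Demazure roots. Put $n_w=\la^{-1}\mu_w$, so that
\[
e(t^u)=\sum_wc_wn_w(u)t^{u+w}\qquad\text{and}\qquad n_w(w)=-1.
\]
Let $w$ be a vertex of the Newton polytope of $d$. Choose a translation invariant total order on $\ZZ^n$ in which $w$ is the largest exponent of $d$. If $a\in A$ has leading term $t^u$, then the coefficient of $t^{u+lw}$ in $e^l(a)$ is
\[
c_w^l\,n_w(u)\,(n_w(u)-1)\cdots(n_w(u)-l+1).
\]
This vanishes for large $l$, so $n_w(u)\in\ZZ$. Such exponents $u$ generate $\ZZ^n$, since $T_0\subseteq\Fract A$. Thus $n_w$ is integer valued.

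Now $w\mapsto n_w$ is an affine map, and every exponent of $d$ is a rational convex combination of vertices. Hence $n_w$ is rational valued for every exponent $w$ of $d$. Applying $\varphi$ to the equations $\la n_w(u)=\omega(w,u)-\varsigma(u)$ gives \eqref{phiinner}.

\smallskip
\emph{Step 2. We normalize the pole of $d$.} The partner $0'$ of the zero ideal has height one and is defined over $\QQ$. So $0'=Ay$ for some $y\in A_\QQ$ which is irreducible in $A$. The polynomial $g(s)=\exp(se)(y)$ is irreducible in $A[s]$, being the image of $y$ under an automorphism. It has positive degree in $s$ because $0'$ is unstable. Since $\theta(y)=g(-1/X)$, Proposition \ref{partner}(b) gives $g(-1/d)=0$. By Gauss's lemma, $g$ is linear. Therefore $c=e(y)$ satisfies
\[
e(c)=0\qquad\text{and}\qquad d=c/y.
\]
By Proposition \ref{partner}(c), $Ay+Ac$ is an invariant ideal properly containing $0'$. By Lemma \ref{chart}, the image of $c$ in $T_{0'}$ is a unit, that is, a scalar times a monomial. Rescaling $X$ rescales $e$, $d$ and $c$ by the same factor, so we may assume that this scalar is $1$.

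\smallskip
\emph{Step 3. We show that $d$ is now rational.} Extend scalars to an algebraic closure $\overline\KK$. In this step, $\{-,-\}$ and $\sig$ denote $\varphi(\la)^{-1}\{-,-\}_\varphi$ and $\varphi(\la)^{-1}\sig_\varphi$. These are defined over $\QQ$, we have $e=\{d,-\}-d\sig$, and $\sig$ is the identity in degree $\chi$.

Let $\gamma$ be a field automorphism of $\overline\KK$, acting on coefficients. By Step 2, $c^\gamma\equiv c\pmod y$. So $r=d^\gamma-d$ lies in $A$, and $\sig(r)=r$. The conjugate derivation
\[
e^\gamma=e+\{r,-\}-r\sig
\]
is locally nilpotent on $A$. We claim that $r=0$.

Put $F=\Fract(\ker e)$ and $\tau=y/c=d^{-1}$. Since $e(\tau)=1$, the algebra $A$ lies in the polynomial ring $F[\tau]$, on which $e=\partial/\partial\tau$. The field $F$ is stable under $\sig$ because $\ker e$ is graded, and it is closed under the bracket by \eqref{ore}. Moreover, $\sig(\tau)=-\tau$, and $\{\tau,a\}=-\sig(a)\tau$ for $a\in F$. Thus the bracket and $\sig$ respect the grading of $F[\tau]$ by powers of $\tau$.

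Suppose that $r\neq0$, and let $b\in F\tau^j$ be its top component. Then $j\ge0$ and $\sig(b)=b$. As $e$ has degree $-1$, the top component of $e^\gamma$ is $\{b,-\}-b\sig$, which sends $b^l$ to $-lb^{l+1}$. Hence $(e^\gamma)^l(r)$ has top component $(-1)^l\,l!\,b^{l+1}\ne0$ for every $l$. This contradicts local nilpotence.

Therefore $d$ is fixed by every automorphism of $\overline\KK$. It follows that $d$, and with it $e$, has rational coefficients.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nonnegative cells in Poisson-Cauchon extensions}\label{cells}

Keep the assumptions of \S\ref{assume}, now with $\KK=\RR$, and write $\phi_s$ for the flow of $e$ on $\RR^{N-1}$.

\subsection{Cells and slices}
The largest invariant ideal vanishing at a given point is prime, by Lemma \ref{minimal}. So the sets $S_P$ partition $\RR^N$. The real points of the chart $T_P$ form an open subset of $V(P)$, which lies in $S_P$ by Lemma \ref{chart}.

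For the purposes of the induction, we \emph{define} $C_P$ to be the set of real points of $T_P$ at which all the variables $t_i$ are positive, and we put $Z_R=\bigsqcup C_P$. Agreement with the definitions in the introduction will follow from Corollary \ref{geometry}(a). The cell $C_P$ is open in $V(P)$, has vanishing ideal $P$, and is semialgebraically homeomorphic to $\RR^{\dim R/P}$. Also $C_P=Z_R\cap S_P$. Since $\theta(a)$ takes the value $a(\phi_{-1/\xi}z)$ at a point $(z,\xi)$, we have
\begin{equation}\label{cellrec}
C_{\wh J}=\{(\phi_{1/\xi}\,p,\ \xi)\mid p\in C_J,\ \xi>0\}\qquad\text{and}\qquad C_{J^0}=C_J\times\{0\}.
\end{equation}

If the cells satisfy (R2), then $Z_R=\Cbar_0$ is closed. In that case $C_P$ is open and closed in $S_P$, and so it is a connected component of $S_P$.

A \emph{slice} at a point $p\in C_K$ is a closed semialgebraic analytic submanifold $\Sigma\subseteq\RR^N$ through $p$, whose tangent space at $p$ is complementary to that of $C_K$. The next lemma will be applied to both $R$ and $A$.

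\begin{lemma}\label{slice}
Assume that the cells of $R$ satisfy {\rm(R2)}. Let $\Sigma$ be a slice at $p\in C_K$, and let $k=\dim C_K$.

{\rm(a)} There is a definable homeomorphism from a neighbourhood of $(0,p)$ in $\RR^k\times\Sigma$ onto a neighbourhood of $p$ in $\RR^N$, which is the identity on $\{0\}\times\Sigma$ and matches $\RR^k\times(\Sigma\cap C_P)$ with $C_P$ for every $P$.

{\rm(b)} Assume also {\rm(R3)}. Let $\rho:\Sigma\cap Z_R\to[0,\infty)$ be continuous, proper and semialgebraic, vanishing only at $p$, and trivial over $(0,\eta]$ compatibly with the cells. Put $\Lambda_P=\Cbar_P\cap\{\rho=\eta\}$. If $P\subsetneq K$, then $\Lambda_P$ is a ball of dimension $\dim C_P-k-1$ with interior $\Lambda_P\cap C_P$. Otherwise $\Lambda_P$ is empty.
\end{lemma}

\begin{proof}
(a) By Lemma \ref{chart}, there are polynomial vector fields $v_1,\dots,v_k$, each Hamiltonian or in $\hfrak$, whose values at $p$ form a basis of the tangent space of $C_K$. Every linear combination of them preserves every $P\in\PP(R)$. Its flow therefore preserves each $V(P)$, hence each $S_P$, and hence each connected component $C_P$. Send $(u,z)$ to the image of $z$ under the time-one flow of $\sum u_iv_i$. This map is analytic near $(0,p)$, and its differential there is invertible.

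(b) Let $P\subsetneq K$. By (a) and Lemma \ref{cancel}, $\Sigma\cap\Cbar_P$ is a manifold near $p$, with interior $\Sigma\cap C_P$ and with $p$ on its boundary. So its link $\Lambda_P$ is a ball. The cone structure and Lemma \ref{cancel} identify the interior of $\Lambda_P$. If $P=K$, then $p$ is an isolated point of $\Sigma\cap\Cbar_P$, and if $P\nsubseteq K$, then $p\notin\Cbar_P$. In both cases $\Lambda_P$ is empty, by triviality.
\end{proof}

\subsection{Positivity of the flow}
For the rest of this section, \emph{assume that the cells of $A$ form a regular decomposition of $Z_A$}.

\begin{proposition}\label{flow}
After replacing $X$ by $-X$ if necessary, the following hold for every mobile $J\in\PP(A)$. The map $(p,s)\mapsto\phi_sp$ is a homeomorphism
\[
C_{J'}\times(0,\infty)\longrightarrow C_J,
\]
and $d_J(\phi_sp)=1/s$. If $p\in C_{J'}$ and $s<0$, then $\phi_sp\notin Z_A$.
\end{proposition}

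\begin{proof}
Write $d=d_J$ and $\Phi(p,s)=\phi_sp$. We first describe the flow on the sets $S_J$ and $S_{J'}$.

If $z\in S_K$, then $K^\flat$ is the largest $e$-stable invariant ideal vanishing at $z$, and this ideal is constant along the orbit of $z$. So $S_J\cup S_{J'}$ is a union of orbits. By Proposition \ref{partner}(c) and Lemma \ref{minimal}, $d$ is a regular function on $S_J$, and at each point of $S_{J'}$ some element of $e(J')$ is nonzero. In particular, if $p\in S_{J'}$, then $\phi_sp\in S_J$ for small $s\ne0$.

By Proposition \ref{partner}(b), the part of $V(\wh{J'})$ lying over $S_J$ is the graph of $d$. On the other hand, a point $(z,\xi)$ with $\xi\ne0$ lies in $V(\wh{J'})$ exactly when $\phi_{-1/\xi}z\in V(J')$. Thus, for $z\in S_J$ and $s\neq0$,
\begin{equation}\label{hit}
\phi_{-s}z\in S_{J'}\iff s\,d(z)=1.
\end{equation}
It follows that an orbit meets $S_{J'}$ at most once, and that $\Phi$ is a homeomorphism
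\[
S_{J'}\times\RR^*\longrightarrow\{z\in S_J\mid d(z)\ne0\},
\]
with inverse $z\mapsto(\phi_{-1/d(z)}z,\,1/d(z))$.

Now let $z=\phi_sp\in C_J$, with $p\in S_{J'}$ and $s\ne0$. The half-open arc of the orbit from $z$ to $p$ lies in $S_J$, hence in the connected component $C_J$. So $p\in\Cbar_J\cap S_{J'}=C_{J'}$. As $C_{J'}$ is connected and $d$ is not identically zero on $C_J$, we conclude that
\[
\{z\in C_J\mid d(z)\neq0\}=\Phi(C_{J'}\times I),
\]
where $I$ is $\RR_{>0}$, $\RR_{<0}$ or $\RR^*$.

If $I=\RR^*$, then $\Phi$ is a continuous injection of $C_{J'}\times\RR$ into $\Cbar_J$, and these manifolds have the same dimension. By invariance of domain, $C_{J'}$ would lie in the interior of $\Cbar_J$, contrary to (R3). So $I$ is a ray, and the complement of the zero set of $d$ in $C_J$ is homeomorphic to a Euclidean space. Since $d$ is a Laurent polynomial on the orthant $C_J$, Lemma \ref{nozeros} shows that it has no zeros there. Therefore $C_J=\Phi(C_{J'}\times I)$.

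It remains to see that the ray $I$ can be made positive for all $J$ at once. If there is a mobile prime, then $0$ is mobile. Choose the sign of $X$ so that $I=\RR_{>0}$ for $J=0$. For $s\ge0$, the map $\phi_s$ then sends $C_0$ into itself, and so it sends $Z_A=\Cbar_0$ into itself. For any mobile $J$ and $s>0$ we obtain $\phi_s(C_{J'})\subseteq Z_A\cap S_J=C_J$, whence $I=\RR_{>0}$. For $s<0$, the set $\phi_s(C_{J'})$ lies in $S_J\setminus C_J$, so it misses $Z_A$.
\end{proof}

We fix the sign of $X$ accordingly.

\begin{corollary}\label{geometry}
{\rm(a)} $\phi_s(Z_A)\subseteq Z_A$ for $s\ge0$. For $p\in Z_A$, the following are equivalent: $p\in C_K$ for some fixed $K$; the flow fixes $p$; and $\phi_{-s}p\in Z_A$ for all $s\ge0$.

{\rm(b)} If $J$ is fixed, then $C_{\wh J}=C_J\times(0,\infty)$. If $J$ is mobile, then
\[
C_{\wh J}=\{(z,\xi)\mid z\in C_J,\ \xi>d_J(z)\},\qquad C_{\wh{J'}}=\{(z,d_J(z))\mid z\in C_J\}.
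\]

{\rm(c)} If $J\subseteq K$ are both mobile, then $J'\subseteq K'$.
\end{corollary}

\begin{proof}
Parts (a) and (b) follow directly from Proposition \ref{flow} and \eqref{cellrec}.

(c) Take $p\in C_K\subseteq\Cbar_J$, and write $p=\lim\phi_{s_i}p_i$ with $p_i\in C_{J'}$ and $s_i>0$. If $s_i\to\infty$ along a subsequence, then $\phi_{-s}p=\lim\phi_{s_i-s}p_i$ lies in $Z_A$ for every $s\ge0$, contrary to (a). So we may assume that $s_i\to s<\infty$. Then $\phi_{-s}p$ lies in $\Cbar_{J'}$ and in $S_K\cup S_{K'}$. Hence $J'$ is contained in $K$ or in $K'$, and $K\subset K'$.
\end{proof}

\begin{proposition}\label{closure}
The cells of $R$ satisfy {\rm(R2)}. Moreover, for $J,K\in\PP(A)$ with $K$ fixed, $\wh J\subseteq K^0$ if and only if $J^\flat\subseteq K$.
\end{proposition}

\begin{proof}
We first check that $Z_R$ is closed. By \eqref{cellrec}, it is closed in the half-space $\xi>0$, and its part in $\xi=0$ is closed. Suppose that $(\phi_{1/\xi_i}p_i,\xi_i)\to(p,0)$, with $p_i\in Z_A$ and $\xi_i>0$. For each $s\geq0$, the point $\phi_{-s}p=\lim\phi_{1/\xi_i-s}\,p_i$ lies in $Z_A$. By Corollary \ref{geometry}(a), $p$ belongs to a fixed cell, and so $(p,0)\in Z_R$.

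It follows that $\Cbar_P\subseteq Z_R\cap V(P)=\bigsqcup_{Q\supseteq P}C_Q$. Conversely, let $Q\supseteq P$. If both or neither of these ideals contain $X$, then $C_Q\subseteq\Cbar_P$ by \eqref{cellrec} and (R2) for $A$. The remaining case is $P=\wh J$ and $Q=K^0$. Here $J^\flat\subseteq K$, by contraction to $A$.

So assume only that $J^\flat\subseteq K$, with $K$ fixed, and let $p\in C_K$. Both assertions will follow once we show that $(p,0)\in\Cbar_{\wh J}$. If $J$ is $e$-stable, then $p\in\Cbar_J$. Since the flow fixes $p$, we get $(p,\xi)\in\Cbar_{\wh J}$ for all $\xi>0$, and we let $\xi\to0$. If $J$ is unstable, put $I=J^\flat$, and choose $p_i\in C_I$ tending to $p$. For each $s>0$, the points $z_i=\phi_sp_i\in C_I$ also tend to $p$, and $0<d_I(z_i)<1/s$. The points $(z_i,d_I(z_i))$ lie in $C_{\wh J}$. As $s$ is arbitrary, $(p,0)$ is in the closure of this cell.
\end{proof}

\subsection{Carrying regularity from $A$ to $R$}

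\begin{theorem}\label{step}
If the cells of $A$ form a regular decomposition of $Z_A$, then, for a suitable sign of $X$, the cells of $R$ form a regular decomposition of $Z_R$.
\end{theorem}

\begin{proof}
Only (R3) remains. Fix $P\in\PP(R)$. We prove, by upward induction on $Q\supseteq P$, that $\Cbar_P$ is a manifold at each point of $C_Q$, and that these points are interior exactly when $Q=P$.

If $P=J^0$ or $P=\wh J$ with $J$ fixed, then $\Cbar_P$ is $\Cbar_J\times\{0\}$ or $\Cbar_J\times[0,\infty)$, and the assertion is clear. For any $I\in\PP(A)$, the map $(z,\xi)\mapsto(\phi_{-1/\xi}z,\xi)$ identifies $\Cbar_{\wh I}\cap\{\xi>0\}$ with $\Cbar_I\times(0,\infty)$. This settles the cases where $X\notin Q$. We are left with
\[
P\in\{\wh J,\ \wh{J'}\}\ \text{ for a mobile }J,\qquad Q=K^0\ \text{ for a fixed }K\supsetneq J.
\]
Let $q=(p,0)\in C_Q$, and write $d=d_J$. Choose an affine slice $\Sigma\subseteq\RR^{N-1}$ at $p\in C_K$. Then $\widetilde\Sigma=\Sigma\times\RR$ is a slice at $q$. By Lemmas \ref{slice}(a) and \ref{cancel}, it suffices to show that the link of $\widetilde\Sigma\cap\Cbar_P$ at $q$ is a ball.

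\smallskip
\emph{Step 1. A model for the link.} We use the boundary of a box which is very thin in the directions of $\Sigma$. Put $\rho(z)=|z-p|$. Apply (T2) to the map $(\eps,z)\mapsto(\eps,\rho(z))$ on the semialgebraic set
\[
\{(\eps,z)\mid\eps>0,\ z\in\Sigma,\ \phi_{-1/\eps}z\in Z_A\},
\]
with the subsets given by the conditions $\phi_{-1/\eps}z\in C_I$. In any finite semialgebraic partition of the plane, one piece contains a region
\[
\{(\eps,\eta)\mid0<\eps\le\eps_0,\ 0<\eta\le\eps^l\}
\]
for some $\eps_0>0$ and some integer $l\ge1$. So the map is trivial over such a region.

Let $f(z,\xi)=\max\{\rho(z)^{1/l},|\xi|\}$. Choose $\eps\le\eps_0$ so small that $f$ is trivial over $(0,\eps]$ on $\widetilde\Sigma\cap Z_R$, compatibly with the cells. Put $\eta=\eps^l$ and $s=1/\eps$. The link in question is
\[
\Lambda=\widetilde\Sigma\cap\Cbar_P\cap\{f=\eps\}.
\]
On it we have $\rho\le\eta$ and $\xi\le\eps$, with equality in at least one of the two.

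Near $q$, the points of $\widetilde\Sigma\cap\Cbar_P$ other than $q$ lie in cells $C_{Q_1}$ with $P\subseteq Q_1\subsetneq Q$, where the induction hypothesis applies. Using Lemma \ref{slice}(a), the cone structure and Lemma \ref{cancel}, we see that $\Lambda$ is a compact manifold with interior $\Lambda\cap C_P$. By Lemma \ref{recognize}, it is enough to prove that $\Lambda\cap C_P$ is an open ball.

\smallskip
\emph{Step 2. Comparison with a link for $A$.} The diffeomorphism $\phi_{-s}$ fixes $C_K$ pointwise, so $\Sigma_s=\phi_{-s}(\Sigma)$ is again a slice at $p$. Put $\rho_s=\rho\circ\phi_s$. By the choice of $l$ and $\eps$, the function $\rho_s$ on $\Sigma_s\cap Z_A$ is trivial over $(0,\eta]$, compatibly with the cells. So Lemma \ref{slice}(b), for $A$, applies to the sets
\[
\Lambda_I=\Sigma_s\cap\Cbar_I\cap\{\rho_s=\eta\},\qquad I\in\PP(A).
\]
In particular, $\Lambda_J$ is a ball with interior $\Lambda_J\cap C_J$. By Proposition \ref{flow},
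\begin{equation}\label{levels}
\{z\in C_J\mid d(z)<\eps\}=\phi_s(C_J),\qquad\{z\in C_J\mid d(z)=\eps\}=\phi_s(C_{J'}).
\end{equation}

\smallskip
\emph{Step 3. The case $P=\wh J$.} Let
\[
U=\{z\in\Sigma\cap C_J\mid\rho(z)\le\eta,\ d(z)<\eps\},\qquad U_1=U\cap\{\rho=\eta\}.
\]
By \eqref{levels}, $\phi_{-s}$ maps $U$ onto $\Sigma_s\cap C_J\cap\{\rho_s\le\eta\}$. Hence $U\cong\Int\Lambda_J\times(0,1]$, with $U_1$ corresponding to $\Int\Lambda_J\times\{1\}$. By Corollary \ref{geometry}(b),
\[
\Lambda\cap C_P=(U\times\{\eps\})\ \cup\ \{(z,\xi)\mid z\in U_1,\ d(z)<\xi\le\eps\}.
\]
Both pieces are closed in their union. The second is a product $U_1\times[1,2)$, and it meets the first in the end $U_1\times\{\eps\}$. Therefore $\Lambda\cap C_P$ is semialgebraically homeomorphic to $\Int\Lambda_J\times(0,2)$, which is an open ball.

\smallskip
\emph{Step 4. The case $P=\wh{J'}$.} Now $C_P$ is the graph of $d$ over $C_J$. Projection to the first factor identifies $\Lambda\cap C_P$ with the set of $z\in\Sigma\cap C_J$ at which $\rho\le\eta$ and $d\le\eps$, with at least one equality. By \eqref{levels}, $\phi_{-s}$ maps this set onto
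\[
G=\Int\Lambda_J\ \cup\ \bigl(\Sigma_s\cap C_{J'}\cap\{\rho_s\le\eta\}\bigr).
\]
If $J'\nsubseteq K$, the second piece is empty, and $G$ is an open ball.

If $J'\subseteq K$, the inclusion is strict, since $K$ is fixed. Then $\Lambda_{J'}$ is a ball of dimension $\dim\Lambda_J-1$ in the boundary of $\Lambda_J$. The set
\[
B=\Sigma_s\cap\Cbar_{J'}\cap\{\rho_s\le\eta\}
\]
is a cone on $\Lambda_{J'}$, so it is a ball of the same dimension as $\Lambda_J$. The balls $B$ and $\Lambda_J$ meet in the common face $\Lambda_{J'}$, and
\[
G=\Int\Lambda_J\cup\Int\Lambda_{J'}\cup\Int B.
\]
By (T1), (T3) and (T4), $G$ is the interior of the ball $\Lambda_J\cup B$. This completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the Main Theorem}

Parts (a) and (b) of Theorem \ref{main} follow from Theorem \ref{step} and Proposition \ref{global}. For part (c), we need a second space with the same poset of cells.

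\begin{lemma}\label{zip}
In the situation of Theorem \ref{step}, the following sets form a regular decomposition of $Z_A\times[0,\infty)$, indexed by $\PP(R)$:
\begin{align*}
C'_{\wh J}&=C_J\times(0,\infty)&&(J\text{ fixed or mobile}),\\
C'_{J^0}&=C_J\times\{0\}&&(J\text{ fixed}),\\
C'_{\wh{J'}}&=(C_J\times\{0\})\cup(C_{J'}\times[0,\infty))&&(J\text{ mobile}).
\end{align*}
Moreover, $\dim C'_P=\dim C_P$ for all $P$.
\end{lemma}

\begin{proof}
The sets clearly partition $Z_A\times[0,\infty)$. For mobile $J$, the flow identifies $C_J\cup C_{J'}$ with $C_{J'}\times[0,\infty)$, so the third set is semialgebraically homeomorphic to $C_{J'}\times\RR$. This gives (R1) and the dimensions. The closures of the three sets are
\begin{equation}\label{zipclosures}
\Cbar_J\times[0,\infty),\qquad\Cbar_J\times\{0\},\qquad(\Cbar_J\times\{0\})\cup(\Cbar_{J'}\times[0,\infty)).
\end{equation}

We check (R2). The second case is clear, since every prime containing a fixed prime is fixed. In the first case, a prime of $R$ contains $\wh J=RJ$ exactly when its contraction $K$ contains $J$. The two cells belonging to a contraction $K$ together make up $C_K\times[0,\infty)$ if $K$ is fixed, and $(C_K\cup C_{K'})\times[0,\infty)$ if $K$ is mobile. Their union over all $K\supseteq J$ is $\Cbar_J\times[0,\infty)$.

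In the third case, Proposition \ref{closure} shows that the primes containing $\wh{J'}$ are the $\wh I$ with $I\supseteq J'$ and the $K^0$ with $K\supseteq J$ fixed. In the region $\xi>0$, their cells make up $\Cbar_{J'}\times(0,\infty)$. In $\xi=0$, they contribute $C_K$ for each fixed $K\supseteq J$, and $C_K\cup C_{K'}$ for each mobile $K$ with $K'\supseteq J'$. By Corollary \ref{geometry}(c) and Lemma \ref{list}(b), the last condition is equivalent to $K\supseteq J$. So the contribution is $\Cbar_J\times\{0\}$, as required.

Condition (R3) is clear in the first two cases. In the third, two manifolds of the same dimension are glued along the manifold $\Cbar_{J'}\times\{0\}$, which has codimension zero in the boundary of each. At a point of $C_{J'}\times\{0\}$, the link consists of two balls glued along their whole boundaries, so it is a sphere. At the other points of $\Cbar_{J'}\times\{0\}$, it consists of two balls glued along a common face, so it is a ball.
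\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start from $R_0=\RR$, and choose the signs of $x_1,\dots,x_N$ one after another by Theorem \ref{step}. The cells of each $R_k$ then form a regular decomposition. By \eqref{cellrec} and Corollary \ref{geometry}(a), their union is the set $Z_k$ of \eqref{Zrec}. Since $C_P=Z_R\cap S_P$, the cells are those defined in the introduction. This proves (a).

(b) The largest element $M$ exists by Lemma \ref{list}(c). It is nonzero, because $\PP(R_1)$ has two elements and embeds in $\PP(R)$. Apply Lemma \ref{slice}(b) to an affine slice at a point of $C_M$, with $\rho$ the distance to that point, and put $L=\Lambda_0$. The interiors of the balls $\Lambda_P$, for $P\neq M$, partition $L$, and $\partial\Lambda_P=\bigcup_{Q\supsetneq P}\Lambda_Q$. After triangulating, $L$ is a PL regular cell complex which satisfies the hypotheses of Proposition \ref{global}. That proposition gives the homeomorphism.

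(c) By Lemma \ref{zip}, Proposition \ref{global} also applies to $Z_A\times[0,\infty)$, with the same $L$. So there is a semialgebraic homeomorphism $Z_R\to Z_A\times[0,\infty)$ taking the closed cells onto the sets \eqref{zipclosures}. By induction, $Z_A$ can be identified with $\RR^{N-1}_{\ge0}$ so that its closed cells are unions of coordinate faces. The sets \eqref{zipclosures} are then unions of coordinate faces of $\RR^N_{\ge0}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
By Theorem \ref{rational}, we may replace $R$ by $\RR\otimes_\QQ R_\QQ$. This preserves the poset and the dimensions of the factor rings. Apply Lemma \ref{slice}(b) at a point of $C_Q$. The ball $\Lambda_P$ has dimension $\dim R/P-\dim R/Q-1=\hgt(Q/P)-1$. Its boundary is a PL regular cell complex whose cells are indexed by the open interval $(P,Q)$, with the order reversed. Coning off the cells in order of increasing dimension gives a PL homeomorphism from this boundary onto the order complex of $(P,Q)$. The remaining assertions are standard consequences of the fact that all open intervals are spheres; see \cite{Bj}.
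\end{proof}

For positively graded algebras, the complex $L$ is a hyperplane section of $Z_R$. The statement then takes the form of the Fomin--Shapiro conjecture.

\begin{corollary}\label{graded}
In Theorem \ref{main}, suppose that some one-parameter subgroup of $\HH$ acts on all the $x_k$ with positive weights. Then $Z_R\cap\{x_1+\cdots+x_N=1\}$ is a regular CW ball of dimension $N-1$. Its cells are its intersections with the $C_P$, for $P\ne\langle x_1,\dots,x_N\rangle$.
\end{corollary}

\begin{proof}
Every bracket $\{x_i,x_j\}$ has positive weight, so $M=\langle x_1,\dots,x_N\rangle$ and $C_M=\{0\}$. By Corollary \ref{geometry}(a) and induction, $Z_R\subseteq\RR_{\ge0}^N$. The positive real points of the one-parameter subgroup preserve the cells, because the variables of the charts are homogeneous. Each of their orbits in $Z_R\setminus\{0\}$ meets each positive level set of $\rho=\sum x_k$ exactly once. So $\rho$ is trivial over $(0,1]$, and Lemma \ref{slice}(b) applies with $\Sigma=\RR^N$.
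\end{proof}

We finish with two examples. The first shows that the choice of signs and the factor $\RR^m$ are both needed.

\begin{example}
Let $R=\RR[x_1,x_2]$, with $\{x_2,x_1\}=1-x_1x_2$ and weights $1,-1$. Here $e_2=\partial/\partial x_1$ and $Z_R=\{x_1>0,\ x_1x_2\ge1\}$. The ideal $M$ is generated by $x_1x_2-1$, so $m=1$, and $L$ is a point. With the opposite sign of $x_2$, the recursion \eqref{Zrec} gives $\{x_2>0,\ x_1x_2\ge-1\}$, which is not closed.
\end{example}

\begin{example}
Fix an integer $b\ge1$. Let $R=\RR[x_1,x_2,x_3,x_4]$, with $x_1$ Poisson central and
\[
\{x_3,x_2\}=x_1-x_2x_3,\quad\{x_4,x_2\}=x_2x_4-(b+1)x_3^b,\quad\{x_4,x_3\}=-x_3x_4 .
\]
Give the generators the weights $(1,1)$, $(1,0)$, $(0,1)$, $(-1,b)$. Then $R$ is Poisson nilpotent, with $h_1=(1,0)$ and $h_2=-h_3=h_4=(1,-1)$. We have $e_3=x_1\,\partial/\partial x_2$ and $e_4=x_3^b\,\partial/\partial x_2$. By Corollary \ref{geometry}(b), the open cell is
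\[
x_1>0,\qquad x_2>0,\qquad x_2x_3>x_1,\qquad x_4(x_2x_3-x_1)>x_3^{b+1}.
\]
Lemma \ref{list} gives eight invariant primes, two each of heights $1$, $2$ and $3$. Corollary \ref{graded} applies to the one-parameter subgroup $(1,2)$. The section of $Z_R$ is a $3$-ball whose boundary has two cells in each dimension.
\end{example}

\end{document}
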